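# Asymptotic formulae for the real moments of random multiplicative functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heap and Lindqvist, and independently Harper, Nikeghbali and Radziwiłł, found an asymptotic formula for the $2q$th moment of the sum of a Steinhaus random multiplicative function when $q$ is a positive integer. For other $q>1$, Harper determined the order of magnitude. We prove the asymptotic formula for every real $q>1$, saving a power of $\log x$ in the error term. We also obtain asymptotics for the Rademacher moments for all real $q>1$, for the pseudomoments of the zeta function for all real $q>0$, and for upper tail probabilities of the Steinhaus sum.

## 1. Introduction

A *Steinhaus* random multiplicative function $f$ is completely multiplicative, with the $f(p)$ independent and uniform on the unit circle. A *Rademacher* one is multiplicative and supported on squarefree integers, with the $f(p)$ independent uniform signs. For fixed $\sigma\le 1/2$ put
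$$\kappa=\tfrac12-\sigma,\qquad L=\log x,\qquad S=S_\sigma(x)=x^{-\kappa}\sum_{n\le x}\frac{f(n)}{n^\sigma}.$$
Let $q_0=(1+\sqrt5)/2$, let $\gamma$ be Euler's constant, and let
$$a(q)=\prod_p\Big(1-\frac1p\Big)^{q^2}\sum_{m\ge0}\binom{q+m-1}{m}^2p^{-m}.$$

### Previously known results

**Integer moments.** For Steinhaus $f$, $q\in\mathbb N$ and $0\le\sigma<1/2$, Heap and Lindqvist [HL] proved
$$\mathbb E|S|^{2q}\sim C_\sigma(q)L^{(q-1)^2},\qquad C_\sigma(q)=\frac{a(q)\beta(q)}{(1-2\sigma)^{2q-1}}\frac{\Gamma(2q-1)}{\Gamma(q)^2}.\tag{1}$$
Here $q^{q-1}\beta(q)$ is the volume of the Birkhoff polytope. The case $\sigma=0$ was obtained independently in [HNR]. Both papers also treat integer Rademacher moments.

**Real $q>1$.** For $\sigma=0$, Harper [H2] proved that $\mathbb E|S|^{2q}\asymp_q L^{(q-1)^2}$ in the Steinhaus case. In the Rademacher case he proved that the order is $L^{(q-1)^2}$, $L^{(q-1)^2}\log L$ or $L^{2q^2-3q}$, according as $q<q_0$, $q=q_0$ or $q>q_0$.

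**Real $q<1$.** For $\sigma=0$, Harper [H1] found the order of magnitude, and Gorodetsky and Wong [GW] found the asymptotic in the Steinhaus case.

**Pseudomoments** (Steinhaus $f$, $\sigma=1/2$). Conrey and Gamburd [CG] found the asymptotic for $q\in\mathbb N$. Bondarenko, Heap and Seip [BHS] proved $\mathbb E|S|^{2q}\gg_q L^{q^2}$ for all $q>0$, and the matching upper bound for $q>1/2$. Gerspach [G] proved the upper bound for $q\le1/2$.

To my knowledge, no asymptotic formula was known for any non-integer $q>1$, or for any pseudomoment with non-integer $q$. We use the results above only to know that our constants are nonzero.

### New results

Let $B$ be a complex Brownian motion with $\mathbb E|B_v|^2=v$, and let $B'$ be a standard real one. Put $\phi_s(v)=e^{-sv}-1$ and define the Gaussian entire functions
$$Y(s)=q\int_0^1\phi_s(v)\frac{dv}v+\int_0^1\phi_s(v)\frac{dB_v}{\sqrt v},$$
$$Y_{\rm R}(s)=\int_0^1\Big(2q\phi_s(v)-\tfrac12\phi_{2s}(v)\Big)\frac{dv}v+\int_0^1\phi_s(v)\frac{dB'_v}{\sqrt v}.$$
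Let $\Gamma_M$ be the segment from $-iM$ to $iM$, indented to the right of $0$ along the unit circle. Define
$$\beta(q)=\lim_{M\to\infty}\beta_M,\qquad \beta_M=e^{\gamma q^2}\,\frac{2\pi}M\,\mathbb E\Big|\frac1{2\pi}\int_0^Me^{Y(iu)+iu}du\Big|^{2q}\qquad(q>1),$$
$$\beta_{\rm R}(q)=\lim_{M\to\infty}e^{\gamma(2q^2-q)}\,\mathbb E\Big|\frac1{2\pi}\int_{-M}^Me^{Y_{\rm R}(iu)+iu}du\Big|^{2q}\qquad(q>q_0),$$
$$\beta_{\rm P}(q)=\lim_{M\to\infty}e^{\gamma q^2}\,\mathbb E\Big|\frac1{2\pi i}\int_{\Gamma_M}e^{Y(s)+s}\frac{ds}s\Big|^{2q}\qquad(q>0).$$
We shall prove that these limits exist and lie in $(0,\infty)$. Below, $\delta>0$ depends on $q$.

**Theorem 1.** *Let $f$ be Steinhaus and $\sigma<1/2$. For every real $q>1$,*
$$\mathbb E\Big|\sum_{n\le x}\frac{f(n)}{n^\sigma}\Big|^{2q}=\big(C_\sigma(q)+O(L^{-\delta})\big)\,x^{q(1-2\sigma)}L^{(q-1)^2},$$
*with $C_\sigma(q)$ as in (1) and $\beta(q)$ as just defined. The estimate is uniform for $q$ in compact subsets of $(1,\infty)$.*

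In particular, our $\beta$ agrees with that of [HL] at the integers $q\ge2$, so it interpolates the normalised Birkhoff volumes. We do not obtain a closed form for it.

For the Rademacher case put $c_q=\Gamma(2q+1)/\Gamma(q+1)^2$ and
$$b_q(t)=\prod_p\Big(1-\frac1p\Big)^{q^2}\big|1-p^{-1-2it}\big|^{q^2-q}\,\frac{|1+p^{-1/2-it}|^{2q}+|1-p^{-1/2-it}|^{2q}}2 .$$
By (4) below, this product converges absolutely and uniformly in $t$.

**Theorem 2.** *Let $f$ be Rademacher and $\sigma<1/2$.*

*(a) If $1<q<q_0$, then*
$$\mathbb E|S|^{2q}\sim\frac{c_q\beta(q)}{2\pi}\Big(\int_0^\infty\frac{b_q(t)|\zeta(1+2it)|^{q^2-q}}{|\kappa+it|^{2q}}dt\Big)L^{(q-1)^2}.$$

*(b) If $q=q_0$, then*
$$\mathbb E|S|^{2q}\sim\frac{c_q\beta(q)b_q(0)}{4\pi\kappa^{2q}}L^{(q-1)^2}\log L.$$

*(c) If $q>q_0$, then*
$$\mathbb E|S|^{2q}=\big(\kappa^{-2q}b_q(0)\beta_{\rm R}(q)+O(L^{-\delta})\big)L^{2q^2-3q}.$$

**Theorem 3.** *Let $f$ be Steinhaus. For every real $q>0$,*
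$$\mathbb E\Big|\sum_{n\le x}\frac{f(n)}{\sqrt n}\Big|^{2q}=\big(a(q)\beta_{\rm P}(q)+O(L^{-\delta})\big)L^{q^2}.$$

**Theorem 4.** *Let $f$ be Steinhaus and $\sigma<1/2$. For every real $q>1$,*
$$\mathbb P\big(|S|>L^{q-1}\big)\sim\frac{C_\sigma(q)}{2q\sqrt{\pi\log L}}\,L^{1-q^2}.$$

For comparison, when $\sigma=0$, Harper's moment bound and Markov's inequality give $O(L^{1-q^2})$ for this probability.

### Method

We cut Perron's integral for $S$ into blocks of length $M/L$. The main step, Proposition 5, shows that for $q>1$ the $2q$th moment is almost additive over the blocks. Each block is then evaluated by a change of measure and a Gaussian approximation.

Several ingredients come from Harper [H1, H2]: conditioning on small primes, using hypercontractivity to reach mean squares of Euler products, and splitting those products at the decorrelation scale. Changes of measure of this kind are standard in multiplicative chaos; see [H1, GW]. The block decomposition and the form of $\beta(q)$ are modelled on Pickands' method for Gaussian extremes [P].

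## 2. Preliminaries

Throughout, $x$ is large and $q>0$, with $q>1$ in the Rademacher case. The constants $C,\delta>0$ may change from line to line. They and the implied constants may depend on $q$ and $\sigma$. In the Steinhaus case they are uniform for $q$ in compact subsets of $(1,\infty)$. We write $\lambda(t)$ for a fixed power of $\log(10+|t|)$, which may also change, and $\|Z\|=(\mathbb E|Z|^{2q})^{1/2q}$.

We treat both models together, with the following notation.

- Steinhaus: $P_p(s)=(1-f(p)p^{-1/2-s})^{-1}$, $\chi=0$, $\mathcal D=\mathbb R$.
- Rademacher: $P_p(s)=1+f(p)p^{-1/2-s}$, $\chi=1$, $\mathcal D=[0,\infty)$.

Put
$$F_{z,y}=\prod_{z<p\le y}P_p,\qquad F_y=F_{1,y},\qquad\theta=\chi(q^2-q),\qquad\Lambda(t)=\min(1,|t|+1/L)^{-\theta}.$$
The function $\Lambda$ is non-increasing on $\mathcal D$. In the Rademacher case, $\theta=1$ exactly when $q=q_0$.

We use two standard consequences of the prime number theorem, valid for $y\ge2$ and real $t$:
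$$\sum_{p\le y}\frac{\log p}{p^{1+it}}=\int_0^{\log y}e^{-itv}dv+O(1+|t|),\tag{2}$$
$$\sum_{p\le y}\frac{\cos(t\log p)}p=-\log\min\Big(1,|t|+\frac1{\log y}\Big)+O(\log\log(10+|t|)).\tag{3}$$

Write $\mathrm c(t)=\cos(t\log p)$. For bounded real $\alpha,\alpha'$, Taylor expansion gives
$$\begin{aligned}p\log\mathbb E|P_p(it)|^{2\alpha}|P_p(it')|^{2\alpha'}={}&\alpha^2+\alpha'^2+2\alpha\alpha'\mathrm c(t-t')+O(p^{-1/2})\\&+\chi\big[(\alpha^2-\alpha)\mathrm c(2t)+(\alpha'^2-\alpha')\mathrm c(2t')+2\alpha\alpha'\mathrm c(t+t')\big].\end{aligned}\tag{4}$$
Hence, for $2\le y\le x$,
$$\mathbb E|F_y(it)|^{2q}\ll\min\big\{(\log y)^{q^2}\Lambda(t)\lambda(t),\ (\log y)^{q^2+\theta}\big\}.\tag{5}$$
If $0<r\le1$, $z=e^{1/r}\le y$, $t\in\mathcal D$ and $t'\ge t+r$, then also
$$\mathbb E|F_{z,y}(it)|^2\asymp r\log y,\qquad\mathbb E|F_{z,y}(it)|^2|F_{z,y}(it')|^{2\alpha}\ll(r\log y)^{1+\alpha^2}\lambda(t)\lambda(t').\tag{6}$$
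Indeed, here the coefficient of $\mathrm c(2t)$ in (4) vanishes. Every other frequency that occurs has size at least $r$, so (3) applies.

Let $k=2\lceil q\rceil-1$, and let $d_k$ be the $k$-fold divisor function. The standard hypercontractive inequality (see [H2, §2]) states that in both models
$$\Big\|\sum_na_nf(n)\Big\|^2\le\sum_nd_k(n)|a_n|^2\tag{7}$$
for finite sums. It therefore holds for absolutely convergent sums too.

Fix any $T\in[L^{2k^2},2L^{2k^2}]$.

**Lemma 1.** *Let $\Gamma$ be a path from $-iT$ to $iT$ in $\Re s\ge0$ that avoids $-\kappa$. Then*
$$\Big\|S-\frac1{2\pi i}\int_\Gamma F_x(s)x^s\frac{ds}{s+\kappa}\Big\|\ll1.$$

*Proof.* Move the path to $\Re s=1/L$ and apply the truncated Perron formula. For all $n\ge1$ this gives
$$\frac1{2\pi i}\int_\Gamma\Big(\frac xn\Big)^s\frac{ds}{s+\kappa}=\Big(\frac nx\Big)^\kappa1_{n\le x}+O\Big(\frac1T+\min\Big(1,\frac1{T|\log(x/n)|}\Big)\Big).$$
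Expand $F_x$ as a Dirichlet series and use (7). The square of the norm in question is
$$\ll\frac{L^k}T+\sum_{|\log(x/n)|\le T^{-1/2}}\frac{d_k(n)}n\ll\frac{L^k}T+T^{-1/4}L^{k^2/2}\ll1,$$
by Cauchy–Schwarz and $\sum_{n\le2x}d_k(n)^2/n\ll L^{k^2}$. ∎

**Lemma 2.** *Let $2\le y\le z$, and let $H\in L^2(\mathbb R)$ be deterministic and supported in $[-\sqrt y,\sqrt y]$. Then*
$$\Big\|\int(F_{y,z}(it)-1)H(t)\,dt\Big\|^2\ll\Big(\frac{\log z}{\log y}\Big)^{k-1}\frac1{\log y}\int|H|^2.$$

*Proof.* Let $h(v)=\int H(t)e^{-itv}dt$. In this proof $m,a,b$ run over integers all of whose prime factors lie in $(y,z]$. By (7), the left side is at most $\sum_{m>1}d_k(m)|h(\log m)|^2/m$.

By the upper bound sieve [MV, §3.2], an interval of length $\sqrt y$ contains $O(\sqrt y/\log y)$ integers with no prime factor $\le y$. Since $a>1$ implies $a>y$, every interval $J$ of length $y^{-1/2}$ satisfies
$$\sum_{a>1,\ \log a\in J}\frac1a\ll\frac{1}{\sqrt y\log y}.$$
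For $m>1$ we have $d_k(m)\le k\sum_{ab=m,\,a>1}d_{k-1}(b)$, where $d_0(b)=1_{b=1}$. Also $\sum_bd_{k-1}(b)/b\ll(\log z/\log y)^{k-1}$. Therefore
$$\sum_{m>1,\ \log m\in J}\frac{d_k(m)}m\ll\Big(\frac{\log z}{\log y}\Big)^{k-1}\frac{1}{\sqrt y\log y}.$$
As in Gallagher's proof of the large sieve, $\sup_J|h|^2\ll\sqrt y\int_J(|h|^2+|h'|^2/y)$. Sum over a partition of $\mathbb R$ into such intervals and apply Plancherel's theorem. ∎

## 3. Additivity over blocks

In this section $q>1$. Call a measurable function $g$ *admissible* if it is supported in $\mathcal D\cap[-T,T]$ and $|g(t)|\le(1+|t|)^{-1}$. For $T^2\le y\le x$, write $\ell=\log y$ and
$$I_y(g)=\int F_y(it)g(t)\,dt,\qquad A_y(g)=\frac1\ell\int|F_y(it)g(t)|^2dt,$$
$$\mu(g)=\int|g(t)|^2\Lambda(t)(1+|t|)^{1/2}dt,\qquad\mu_*=\int_{\mathcal D}\frac{\Lambda(t)\,dt}{(1+|t|)^{3/2}}.$$
Then $\mu(g)\le\mu_*$. Moreover $\mu_*\asymp1$ if $\theta<1$, and $\mu_*\asymp\log L$ if $\theta=1$. Put
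$$\eta=(q-1)\min(q-1,1)>0.$$

**Lemma 3.** *For admissible $g$, $t\in\mathcal D$ and $0\le d\le1$,*
$$\mathbb E\Big[|F_y(it)|^2\Big(\int_{t+d}^\infty|F_y(it')g(t')|^2dt'\Big)^{q-1}\Big]\ll\frac{\ell^{q^2-q+1}\Lambda(t)\lambda(t)}{(1+\ell d)^{\eta}}.$$

*Proof.* Let $V(J)$ be the same expectation with the integral taken over $J$, and put $\alpha=\max(1,q-1)$. Then $V^{1/\alpha}$ is subadditive in $J$. This follows from concavity if $q\le2$, and from Minkowski's inequality if $q>2$.

For $J_0=[t,t+1/\ell]$, the inequalities of Hölder and Minkowski together with (5) give
$$V(J_0)\le\|F_y(it)\|^2\Big(\int_{J_0}\|F_y(it')\|^2dt'\Big)^{q-1}\ll\ell^{q^2-q+1}\Lambda(t)\lambda(t).$$

For $1/\ell\le r<1$ let $J_r=[t+r,t+2r]$, and let $J_1=[t+1,\infty)$. Given $r\in[1/\ell,1]$, put $z=e^{1/r}$ and $G=F_{z,y}$. Let $\mathbb E'$ denote expectation over the primes in $(z,y]$, weighted by $|G(it)|^2/\mathbb E|G(it)|^2$. By (6),
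$$\big(\mathbb E'|G(it')|^{2\alpha}\big)^{1/\alpha}\ll(r\ell)^\alpha\lambda(t)\lambda(t')\qquad(t'\in J_r).$$
Since $q-1\le\alpha$, Jensen's inequality and Minkowski's inequality in $L^\alpha$ give
$$\mathbb E'\Big(\int_{J_r}|F_y(it')g(t')|^2dt'\Big)^{q-1}\ll(r\ell)^{\alpha(q-1)}\lambda(t)\Big(\int_{J_r}|F_z(it')g(t')|^2\lambda(t')dt'\Big)^{q-1}.$$
Multiply by $|F_z(it)|^2\,\mathbb E|G(it)|^2$ and average over the primes $p\le z$, using Hölder and Minkowski as for $J_0$. We have $\Lambda(t')\le\Lambda(t)$ and $\int_{J_r}|g|^2\lambda\ll r$. Hence (5) gives
$$V(J_r)\ll(r\ell)^{1+\alpha(q-1)}\,r^{q-1-q^2}\Lambda(t)\lambda(t)=\ell^{q^2-q+1}(r\ell)^{-\eta}\Lambda(t)\lambda(t).$$

Cover $[t+d,\infty)$ by $J_1$, the intervals $J_r$ with $r=2^j\max(d,1/\ell)<1$ and $j\ge0$, and also $J_0$ if $d<1/\ell$. Subadditivity and summation of a geometric series finish the proof. ∎

**Lemma 4.** *For admissible $g$ and $T^2\le y\le x$,*
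$$\mathbb EA_y(g)^q\ll\ell^{(q-1)^2}\mu(g),\qquad\mathbb E|I_y(g)|^{2q}\ll\ell^{(q-1)^2}\mu(g)+(\log L)^C\int|g|.$$

*Proof.* For integrable $h\ge0$ we have $(\int h)^q=q\int h(t)(\int_t^\infty h)^{q-1}dt$. The first bound therefore follows from Lemma 3 with $d=0$.

For the second, put $y_j=y^{2^{-j}}$ and choose $j_0\ge0$ with $T^2\le y_{j_0}<T^4$. For $1\le j\le j_0$, condition on the primes up to $y_j$ and apply Lemma 2 with $H(t)=F_{y_j}(it)g(t)$. This gives
$$\mathbb E|I_{y_{j-1}}(g)-I_{y_j}(g)|^{2q}\ll\mathbb EA_{y_j}(g)^q\ll(2^{-j}\ell)^{(q-1)^2}\mu(g).$$
The corresponding norms sum geometrically. Finally, $\|I_{y_{j_0}}(g)\|\ll(\log L)^C\int|g|$ by (5), and $\int|g|\ll\log L$. ∎

The right sides in Lemma 4 are additive over functions with disjoint supports.

**Proposition 5.** *Let $\psi:\mathbb C\to\mathbb C$ satisfy $\psi(0)=0$ and*
$$|\psi(u)-\psi(v)|\ll|u-v|(|u|+|v|)^{2q-1}.$$
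*Let $g$ be admissible and $2\le M\le\sqrt L$. Put $t_j=jM/L$ and $g_j=g1_{[t_j,t_{j+1})}$. Then*
$$\mathbb E\Big|\psi(I_x(g))-\sum_j\psi(I_x(g_j))\Big|\ll M^{-\delta}L^{(q-1)^2}\mu_*.$$

*Proof.* Write $\mathcal E=L^{(q-1)^2}\mu_*$. Let $y=x^{1/U}$, where $1\le U\le M$ will be chosen later. Put $R_j=I_x(g_j)-I_y(g_j)$ and $R=\sum_jR_j$.

*Step 1: removing $I_y$.* Since $\ell\ge\sqrt L$, Lemma 4 gives
$$\mathbb E|I_y(g)|^{2q}+\sum_j\mathbb E|I_y(g_j)|^{2q}\ll U^{-(q-1)^2}\mathcal E.$$
With $x$ in place of $y$ it gives the bound $O(\mathcal E)$. By Hölder's inequality, we may replace $I_x(g)$ by $R$ and each $I_x(g_j)$ by $R_j$, at a total cost $O(U^{-(q-1)^2/(2q)}\mathcal E)$.

*Step 2: isolating one block.* Condition on the primes up to $y$. This fixes $a_j=A_y(g_j)$, their sum $A=A_y(g)$, and an index $j^*$ maximising $a_j$. Put $A'=A-a_{j^*}$. We have
$$\Big|\psi(R)-\sum_j\psi(R_j)\Big|\ll|R-R_{j^*}|\,(|R|+|R_{j^*}|)^{2q-1}+\sum_{j\ne j^*}|R_j|^{2q}.$$
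By Lemma 2, the squared conditional $L^{2q}$ norms of $R$, $R_j$ and $R-R_{j^*}$ are $O(U^{k-1})$ times $A$, $a_j$ and $A'$ respectively. Also $\sum_{j\ne j^*}a_j^q\le A'^q$. So the conditional expectation of the last display is $O(U^CA'^{1/2}A^{q-1/2})$. Since $\mathbb EA^q\ll\mathcal E$, Hölder's inequality gives
$$\mathbb E\Big|\psi(R)-\sum_j\psi(R_j)\Big|\ll U^C(\mathbb EA'^q)^{1/(2q)}\mathcal E^{1-1/(2q)}.\tag{8}$$

*Step 3: the other blocks are small.* We claim that
$$(A'/2)^q\le\sum_ja_j\Big(\sum_{i>j}a_i\Big)^{q-1}.\tag{9}$$
Suppose $A'>0$, and let $m$ be the least index with $\sum_{j\le m}a_j\ge A'/2$. Then $\sum_{j\le m}a_j<A'/2+a_{j^*}$, so $\sum_{i>m}a_i>A'/2$. The terms $j\le m$ alone now give (9).

Let $d(t)$ be the distance from $t$ to the right endpoint of its block. By (9) and Lemma 3,
$$\mathbb EA'^q\ll\ell^{(q-1)^2}\int_{\mathcal D}\frac{\Lambda(t)}{(1+|t|)^{3/2}}(1+\ell d(t))^{-\eta}dt.$$
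The points with $d(t)>\sqrt M/L$ contribute at most $(U/\sqrt M)^\eta\mu_*$ to the integral. The remaining points form the rightmost proportion $M^{-1/2}$ of each block. They contribute $O(M^{-1/2}\mu_*)$, because $\Lambda$ is non-increasing and $1+|t|$ varies by a bounded factor on a block. Thus
$$\mathbb EA'^q\ll U^\eta M^{-\min(\eta,1)/2}\mathcal E.$$
Insert this in (8) and take $U$ to be a sufficiently small fixed power of $M$. ∎

## 4. Gaussian approximation near one point

Fix $t\in\mathcal D$ and put $m(t)=\mathbb E|F_x(it)|^{2q}$. Let $\mathbb P_t$ be the probability measure with density $|F_x(it)|^{2q}/m(t)$, and let $\mathbb E_t$ be its expectation. The $f(p)$ remain independent under $\mathbb P_t$.

Let $M\ge2$ and $\Omega_M=\{s:0\le\Re s\le1,\ |\Im s|\le M\}$. For $s\in\Omega_M$ and $p\le x$ define
$$X_p(s)=\log P_p(it+s/L)-\log P_p(it),\qquad X=\sum_{p\le x}X_p.$$
Then $F_x(it+s/L)=F_x(it)e^{X(s)}$. Put
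$$v_p=\frac{\log p}L,\qquad u_p=\frac{\min(1,Mv_p)}{\sqrt p},\qquad\omega_p=f(p)p^{-it},\qquad e_p=\mathbb E\omega_p^2=\chi p^{-2it}.$$
Taylor expansion gives
$$X_p(s)=\frac{\omega_p\phi_s(v_p)}{\sqrt p}+(-1)^\chi\frac{\omega_p^2\phi_{2s}(v_p)}{2p}+O\Big(\frac{u_p}p\Big),\qquad |X_p(s)|\ll u_p.$$
The law of $f(p)$ under $\mathbb P_t$ has density $1+q(\omega_p+\overline{\omega_p})/\sqrt p+O(1/p)$ with respect to its original law. Writing $^\circ$ for centring, we obtain
$$\begin{aligned}\mathbb E_tX_p(s)&=p^{-1}\big(q(1+e_p)\phi_s(v_p)-\tfrac12e_p\phi_{2s}(v_p)\big)+O(u_p/p),\\ \mathbb E_tX_p^\circ(s)\overline{X_p^\circ(s')}&=p^{-1}\phi_s(v_p)\overline{\phi_{s'}(v_p)}+O(u_p/p),\\ \mathbb E_tX_p^\circ(s)X_p^\circ(s')&=p^{-1}e_p\phi_s(v_p)\phi_{s'}(v_p)+O(u_p/p).\end{aligned}\tag{10}$$
Mertens' estimates give
$$\sum_p u_p^2\le\sum_p\frac{u_p}{\sqrt p}\ll\log M,\qquad\sum_p u_p^3\le\sum_p\frac{u_p}p\ll\frac ML.$$
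They also give $\sum_{p\le z}u_p/\sqrt p\ll M\log z/L$ and $\sum_{p\le z}u_p^2\ll(M\log z/L)^2$. So Hoeffding's lemma shows that, for fixed $b\ge1$ and $1\le z\le x$,
$$\mathbb E_t\Big|\exp\sum_{z<p\le x}X_p(s)\Big|^b\ll M^C,\qquad\mathbb E_t\Big|\sum_{p\le z}X_p(s)\Big|^b\ll\Big(\frac{M\log z}L\Big)^b.\tag{11}$$
These bounds hold for all $x\ge2$, with constants depending on $b$.

**Lemma 6.** *Define $(\mathcal Y,\varepsilon)$ to be*

- *$(Y,1/L)$ in the Steinhaus case;*
- *$(Y_{\rm R},1/L)$ in the Rademacher case with $t=0$;*
- *$(Y,(t+1/t)/L)$ in the Rademacher case with $t>0$.*

*Suppose $\varepsilon\le1$, and let $\nu$ be a complex measure on $\Omega_M$ of total variation $O(M)$. Then*
$$\mathbb E_t\Big|\int e^Xd\nu\Big|^{2q}=\mathbb E\Big|\int e^{\mathcal Y}d\nu\Big|^{2q}+O(M^C\varepsilon^\delta),$$
*and both expectations are $O(M^C)$.*

*Proof.* For $\Re s\ge0$ and $|s|\ll M$, the function $\phi_s(v)/v$ and its derivative are $O(M^2)$ on $[0,1]$. Partial summation from (2) gives
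$$\sum_{p\le x}\frac{\phi_s(v_p)}p=\int_0^1\phi_s(v)\frac{dv}v+O\Big(\frac{M^2}L\Big),\qquad\sum_{p\le x}\frac{\phi_s(v_p)}{p^{1+2it}}\ll\frac{M^2(t+1/t)}L\quad(t>0).$$
Note that $\phi_s\phi_{s'}=\phi_{s+s'}-\phi_s-\phi_{s'}$. So (10) shows that the means and covariances of the real and imaginary parts of $X$ and $\mathcal Y$ agree on $\Omega_M$ up to $O(M^2\varepsilon)$. The mean and variance of $\mathcal Y(s)$ are $O(\log M)$. Together with (11), this proves the bounds $O(M^C)$.

We now use the Slepian–Stein interpolation. By approximation with Riemann sums, it suffices to treat $\nu=\sum_{i\le n}\nu_i\delta_{s_i}$, with bounds independent of $n$. Regard $X$ (under $\mathbb P_t$) and $\mathcal Y$ as independent vectors in $\mathbb C^n=\mathbb R^{2n}$. For $0<\xi\le1$ put
$$\Psi(W)=\Big(\xi^2+\Big|\sum_i\nu_ie^{W_i}\Big|^2\Big)^q,\qquad D(W)=\Big(1+\sum_i|\nu_ie^{W_i}|\Big)^{2q+3}.$$
By the chain rule, the absolute values of all partial derivatives of $\Psi$ of orders $1$, $2$ and $3$ have sum $O(\xi^{-3}D(W))$. Changing every coordinate of $W$ by $O(1)$ changes $D(W)$ by a bounded factor.

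For $0<\rho<1$ let
$$W_\rho=\rho\,\mathbb EX+(1-\rho)\mathbb E\mathcal Y+\sqrt\rho\,X^\circ+\sqrt{1-\rho}\,\mathcal Y^\circ.$$
As in (11), $\mathbb ED(W_\rho)\ll M^C$. The vector $W_\rho-\sqrt\rho X_p^\circ$ is independent of $X_p^\circ$. Taylor expansion about it gives, with $a,b$ indexing real coordinates,
$$\sum_a\mathbb E\big[X^\circ_{p,a}\partial_a\Psi(W_\rho)\big]=\sqrt\rho\sum_{a,b}\operatorname{Cov}(X_{p,a},X_{p,b})\,\mathbb E\,\partial_a\partial_b\Psi(W_\rho)+O(\rho u_p^3\xi^{-3}M^C).$$
Gaussian integration by parts gives the same identity for $\mathcal Y^\circ$, with $\sqrt{1-\rho}$ in place of $\sqrt\rho$ and no error term. Hence
$$\frac d{d\rho}\mathbb E\Psi(W_\rho)\ll\xi^{-3}M^C\Big(M^2\varepsilon+\sum_pu_p^3\Big)\ll\xi^{-3}M^C\varepsilon.$$
Integrate over $\rho$. Replacing $\xi$ by $0$ in $\Psi$ at the two endpoints costs $O(\xi^{\min(2q,2)}M^C)$. Take $\xi=\varepsilon^{1/4}$. ∎

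We also need the size of $m(t)$. By (4) and Mertens' theorem,
$$m(t)=(e^\gamma L)^{q^2}\big(1+O(1/L)\big)\times\begin{cases}a(q)&\text{(Steinhaus)},\\ b_q(t)\prod_{p\le x}|1-p^{-1-2it}|^{-\theta}&\text{(Rademacher)}.\end{cases}\tag{12}$$
At $t=0$ the last product is $(e^\gamma L)^\theta(1+O(1/L))$. If $t>0$ is bounded and $Lt\to\infty$, it is asymptotic to $|\zeta(1+2it)|^\theta$, because $\sum_{p>x}p^{-1-2it}\ll(t+1/t)/L$ by (2).

## 5. Proofs of the theorems

We shall repeatedly use the following observation. Suppose that $v_M$ is independent of $x$ and
$$u(x)=v_M+O(M^{-\delta}+M^CL^{-\delta})\qquad(2\le M\le\sqrt L).\tag{13}$$
Comparing two values of $M$ and letting $x\to\infty$ shows that $v_M$ converges to some $v$, with $v_M=v+O(M^{-\delta})$. Taking $M$ to be a small power of $L$ then gives $u(x)=v+O(L^{-\delta'})$ for some $\delta'>0$.

### 5.1. A single block

Let $q>1$, $\kappa>0$ and $2\le M\le\sqrt L$. Choose $T$ to be a multiple of $M/L$, and set
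$$w(t)=\frac1{\kappa+it},\qquad g(t)=\frac{x^{it}w(t)}{2\pi}1_{\mathcal D\cap[-T,T)}(t).$$
This $g$ is a constant multiple of an admissible function. By Lemma 1, $\|S-I_x(g)\|\ll1$ in the Steinhaus case. In the Rademacher case $F_x(-it)=\overline{F_x(it)}$, so $\|S-2\Re I_x(g)\|\ll1$. By Lemma 4 and Hölder's inequality, these errors change the moments considered below by $O(L^{(q-1)^2-\delta}\mu_*)$.

For a block in the support of $g$, with left endpoint $t=t_j$, and for $1\le z\le x$, put
$$Z_z=\frac1{2\pi}\int_0^M\exp\Big(iu+\sum_{z<p\le x}X_p(iu)\Big)du.$$
This depends only on the primes above $z$. Use (11), the estimate $w(t+u/L)=w(t)(1+O(M/L))$, and the inequality $|e^a-e^b|\le|a-b|(|e^a|+|e^b|)$. They give
$$I_x(g_j)=L^{-1}w(t)x^{it}F_x(it)\,(Z_z+\mathcal R_z),\tag{14}$$
where, in each fixed $L^b(\mathbb P_t)$, we have $Z_z=O(M^C)$ and $\mathcal R_z=O(M^C\log(2z)/L)$. Applying Lemma 6 to $Z_1$, we deduce
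$$\mathbb E_t|Z_z|^{2q}=\frac M{2\pi}e^{-\gamma q^2}\beta_M+O\Big(M^C\Big(\varepsilon^\delta+\frac{\log2z}L\Big)\Big).\tag{15}$$

### 5.2. Proof of Theorem 1

Apply Proposition 5 with $\psi(u)=|u|^{2q}$. Evaluate each block by (12), (14) and (15), with $z=1$. Comparison with an integral gives
$$\frac M{2\pi L}\sum_j|w(t_j)|^{2q}=\frac1{2\pi}\int_{\mathbb R}\frac{dt}{(\kappa^2+t^2)^q}+O\Big(\frac ML\Big)=\frac{\Gamma(2q-1)}{\Gamma(q)^2(2\kappa)^{2q-1}}+O\Big(\frac ML\Big).$$
Therefore
$$\frac{\mathbb E|S|^{2q}}{L^{(q-1)^2}}=\frac{a(q)\Gamma(2q-1)}{\Gamma(q)^2(2\kappa)^{2q-1}}\beta_M+O(M^{-\delta}+M^CL^{-\delta}).$$
This has the form (13), so $\beta(q)$ exists and the asymptotic formula holds. Harper's lower bound for $\sigma=0$ shows that $\beta(q)>0$. ∎

### 5.3. Proof of Theorem 2(a) and (b)

Fix $M\ge2$ and $K\ge1$. Consider blocks with $(\log L)/L\le t=t_j\le K$. All the estimates for these blocks will be uniform in $j$. In (14) and (15) take $\log z=\sqrt{L/t}$. Then $\varepsilon\to0$, $\log z/L\to0$ and $t\log z\to\infty$.

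We first show that $\vartheta=\arg F_z(it)$ becomes equidistributed under $\mathbb P_t$. We have
$$\arg P_p(it)=-f(p)\sin(t\log p)/\sqrt p+O(1/p),$$
and this has variance $\sin^2(t\log p)/p+O(p^{-3/2})$. For each fixed integer $n\ne0$, independence and (3) give
$$|\mathbb E_te^{in\vartheta}|\ll_n\exp\Big(-\frac{n^2}2\sum_{p\le z}\frac{\sin^2(t\log p)}p\Big)\ll_{n,K}(t\log z)^{-n^2/4}\to0.$$
The function $|2\cos u|^{2q}$ has mean $c_q$. Approximating it uniformly by trigonometric polynomials, we find
$$\mathbb E_t|2\Re(e^{i\vartheta}v)|^{2q}=(c_q+o(1))|v|^{2q}$$
uniformly in $v\in\mathbb C$. Now $\vartheta$ is independent of the pair $(Z_z,F_{z,x}(it))$. So (12), (14) and (15) give
$$\mathbb E|2\Re I_x(g_j)|^{2q}=(c_q\beta_M+o(1))\,L^{(q-1)^2}\,\frac M{2\pi L}\,\frac{b_q(t_j)|\zeta(1+2it_j)|^\theta}{|\kappa+it_j|^{2q}}.\tag{16}$$
Apply Proposition 5 with $\psi(u)=|2\Re u|^{2q}$.

In case (a) we have $\theta<1$ and $\mu_*\asymp1$. By Lemma 4, the blocks with $t_j\notin[1/K,K]$ contribute
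$$\ll(K^{\theta-1}+K^{-1/2}+o(1))L^{(q-1)^2}.$$
On the other blocks, (16) gives a Riemann sum for the integral over $[1/K,K]$. Let $x\to\infty$, and then let $K,M\to\infty$.

In case (b) we have $\theta=1$ and $\mu_*\asymp\log L$. Take $K=1$. By Lemma 4, the blocks with $t_j\notin[(\log L)/L,1]$ contribute $O(L^{(q-1)^2}\log\log L)$. Since $b_q$ is continuous and $|\zeta(1+2it)|\sim1/(2t)$ as $t\downarrow0$, the sum of (16) over the other blocks is
$$\Big(\frac{c_q\beta_Mb_q(0)}{4\pi\kappa^{2q}}+o(1)\Big)L^{(q-1)^2}\log L.$$
Let $x\to\infty$ and then $M\to\infty$. ∎

### 5.4. Proof of Theorem 2(c)

Now $\theta>1$. Take $\Gamma=[-iT,iT]$ in Lemma 1, and let $2\le M\le\sqrt L$. By Lemma 4, the part of the integral with $|t|>M/L$ has $2q$th moment
$$\ll L^{(q-1)^2}(M/L)^{1-\theta}=M^{1-\theta}L^{2q^2-3q}.$$
On the remaining part, $w(t)=\kappa^{-1}(1+O(M/L))$. By (11) and Lemma 6 at $t=0$, this part has $2q$th moment
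$$\frac{m(0)}{(\kappa L)^{2q}}\Big(\mathbb E\Big|\frac1{2\pi}\int_{-M}^Me^{Y_{\rm R}(iu)+iu}du\Big|^{2q}+O(M^CL^{-\delta})\Big).$$
By (12) and the triangle inequality, $u(x)=(L^{3q-2q^2}\mathbb E|S|^{2q})^{1/(2q)}$ satisfies (13). This proves that $\beta_{\rm R}(q)$ exists and gives the formula. Positivity follows from Harper's lower bound. ∎

### 5.5. Proof of Theorem 3

Here $\kappa=\theta=0$. Let $2\le M\le\sqrt L$. In Lemma 1, take the path $L^{-1}\Gamma_M$, continued along the imaginary axis to $\pm iT$. By (12) and Lemma 6, the integral over $L^{-1}\Gamma_M$ has $2q$th moment
$$a(q)(e^\gamma L)^{q^2}\Big(\mathbb E\Big|\frac1{2\pi i}\int_{\Gamma_M}e^{Y(s)+s}\frac{ds}s\Big|^{2q}+O(M^CL^{-\delta})\Big).$$
Divide the rest of the path into the sets $E_r=\{r<|t|\le\min(2r,1)\}$, for $r=2^jM/L<1$ with $j\ge0$, and the set $E_1=\{1<|t|\le T\}$. Put
$$N_r=\int_{E_r}F_x(it)x^{it}\frac{dt}t.$$

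If $q>1$, apply Lemma 4 to the admissible function $\frac r2x^{it}t^{-1}1_{E_r}$. For each of these $r\le1$ we get
$$\mathbb E|N_r|^{2q}\ll r^{1-2q}L^{(q-1)^2}=L^{q^2}(rL)^{1-2q}.$$

Suppose instead that $q\le1$, so that $k=1$. For $r<1$ put $z=e^{1/r}$ and write $F_x=F_z+F_z(F_{z,x}-1)$. Apply Cauchy–Schwarz to the first term. Apply Lemma 2 to the second, conditionally on the primes up to $z$. This gives
$$\mathbb E|N_r|^{2q}\ll\mathbb E\Big[|F_z(0)|^{2q}\Big(\frac1r\int_{-2r}^{2r}\Big|\frac{F_z(it)}{F_z(0)}\Big|^2dt\Big)^q\Big]\ll\mathbb E|F_z(0)|^{2q}\ll L^{q^2}(rL)^{-q^2}.$$
For the middle step we used Jensen's inequality under the measure weighted by $|F_z(0)|^{2q}$, and then (11) with $x$ replaced by $z$ and $M=2$. For $r=1$, use the same decomposition with $z=T^2$. Lemma 2 and (5), both with $q=1$, give $\mathbb E|N_1|^2\ll(\log L)^3$.

The functional $N\mapsto(\mathbb E|N|^{2q})^{1/\max(1,2q)}$ is subadditive. So in both cases $\mathbb E|\sum_rN_r|^{2q}\ll M^{-\delta}L^{q^2}$, and
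$$u(x)=(L^{-q^2}\mathbb E|S|^{2q})^{1/\max(1,2q)}$$
satisfies (13). This proves that $\beta_{\rm P}(q)$ exists and gives the formula. Positivity follows from the lower bound of [BHS]. ∎

### 5.6. Proof of Theorem 4

We use the classical combination of exponential tilting and a local limit theorem. Let $\widetilde{\mathbb E}$ be expectation weighted by $|S|^{2q}/\mathbb E|S|^{2q}$. Put
$$V=\log|S|-(q-1)\log L,\qquad\varphi(\tau)=\widetilde{\mathbb E}e^{i\tau V},\qquad h_0(v)=e^{-2qv}1_{v>0}.$$
By Theorem 1,
$$\mathbb P(|S|>L^{q-1})=L^{-2q(q-1)}\,\mathbb E|S|^{2q}\;\widetilde{\mathbb E}h_0(V)\sim C_\sigma(q)L^{1-q^2}\,\widetilde{\mathbb E}h_0(V).\tag{17}$$

The uniformity in Theorem 1 shows that $C_\sigma$ is continuous. Applying that theorem at $q+u/(2\sqrt{\log L})$ gives $\widetilde{\mathbb E}e^{uV/\sqrt{\log L}}\to e^{u^2/4}$ for each real $u$. Hence $V/\sqrt{\log L}$ converges in law to $N(0,1/2)$, and
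$$\varphi(\tau/\sqrt{\log L})\to e^{-\tau^2/4}.\tag{18}$$

Next we show that, for each fixed $K$,
$$|\varphi(\tau)|\ll_KL^{-\tau^2/8}+L^{-\delta}\qquad(|\tau|\le K).\tag{19}$$
Apply Proposition 5 with $\psi(u)=|u|^{2q+i\tau}$ and with $M$ a sufficiently small power of $L$. Take $\log z=\sqrt L$ in (14). By independence, with $t=t_j$,
$$|\mathbb E\psi(I_x(g_j))|\le\frac{|w(t)|^{2q}m(t)}{L^{2q}}\Big(\big|\mathbb E_t|F_z(it)|^{i\tau}\big|\;\mathbb E_t|Z_z|^{2q}+O_K(M^CL^{-1/2})\Big).$$
Under $\mathbb P_t$, the variable $\log|P_p(it)|$ is $O(p^{-1/2})$ and has variance $1/(2p)+O(p^{-3/2})$. Therefore
$$\big|\mathbb E_t|F_z(it)|^{i\tau}\big|\ll_K(\log z)^{-\tau^2/4}=L^{-\tau^2/8}.$$
Also $\mathbb E_t|Z_z|^{2q}\ll M$ by (15), and $\sum_j|w(t_j)|^{2q}\ll L/M$. Summing over $j$ and dividing by $\mathbb E|S|^{2q}$ proves (19).

Let $h$ be continuous and integrable, with $\widehat h(\tau)=\int h(v)e^{-i\tau v}dv$ compactly supported. By Fourier inversion, (18) and (19),
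$$\sqrt{\pi\log L}\;\widetilde{\mathbb E}h(V)=\frac{\sqrt{\pi\log L}}{2\pi}\int\widehat h(\tau)\varphi(\tau)\,d\tau\longrightarrow\int h.\tag{20}$$

The Beurling–Selberg construction [V] gives a minorant and a majorant of this type for the indicator of any bounded interval. Their Fourier transforms are supported in $[-K,K]$, and their $L^1$ errors are $O(1/K)$, uniformly in the interval. Since
$$h_0=\int_0^\infty2qe^{-2qb}1_{(0,b)}\,db,$$
averaging gives such a minorant and majorant for $h_0$. Letting $K\to\infty$ shows that $\sqrt{\pi\log L}\;\widetilde{\mathbb E}h_0(V)\to\int h_0=1/(2q)$. Together with (17), this proves the theorem. ∎
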